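\documentclass[journal, onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\iid}{\textit{i.i.d.}}
\newcommand{\Bin}{\mathrm{Bin}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}
\title{Determining a Boolean Function from Its Low-Degree Fourier Coefficients via Entropy Absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we find how many Fourier levels are needed to identify a typical Boolean function of $n$ variables. We prove that the threshold degree for identification is $n/2-(\frac12+o(1))\sqrt{n\ln n}$. Above it, all but a doubly exponentially small fraction of functions are determined by their low-degree coefficients. Below it, a typical function shares these coefficients with $2^{(1-o(1))2^n}$ others. The best previous upper bound was $\lceil n/2\rceil$, which uses at least half of the spectrum, whereas ours uses a fraction $n^{-1/2+o(1)}$. We also prove that the number of correlation-immune functions drops from $2^{(1-o(1))2^n}$ to $2^{o(2^n)}$ at the same degree. The proof extends the absorption of discrete entropy under the real Hadamard transform from single coefficients to entire Fourier levels, using a new entropy power inequality for isotropic integer vectors.
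\end{abstract}

\section{Introduction}

\subsection{Related Works}
Let $N=2^n$. A Boolean function $f:\{0,1\}^n\to\{-1,1\}$ is determined by its $N$ Fourier coefficients $\hat f(S)$, $S\subset[n]$, and a classical question asks when those with $|S|\le d$ already suffice. These coefficients are known as the degree-$d$ Chow parameters of $f$. They carry the same information as the $d$-way marginals of the set $f^{-1}(1)$. Chow \cite{Chow} proved that $d=1$ suffices for linear threshold functions. Bruck \cite{Bruck} extended this to signs of polynomials of degree $d$.

For a uniformly random $f$, Chen \cite{Chen} recently placed the transition within $O(\sqrt{n\log n})$ of $n/2$. His counting argument shows that uniqueness fails for $d\le n/2-\sqrt{(n/2)(\ln n+\omega(1))}$. His positive result applies above $n/2$ and rests on Fourier truncation; see also \cite{OS}. Anthony \cite{Anthony} then proved that almost every Boolean function is the sign of a polynomial of degree $\lceil n/2\rceil$, and of none of degree below $\lfloor n/2\rfloor$. With Bruck's theorem this gives uniqueness at $d=\lceil n/2\rceil$, the best upper bound known to us. It is also the end of that method. By linear programming duality, $f$ is the sign of a polynomial of degree $d$ exactly when it is determined among all $[-1,1]$-valued functions. Any improvement must therefore use the integrality of $f$. The location of the transition between the two bounds has remained open.

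A related problem comes from cryptography and design theory. A function is correlation-immune of order $d$ if its coefficients of degrees $1,\dots,d$ vanish \cite{Sieg,XM}. Equivalently, $f^{-1}(1)$ is a simple orthogonal array of strength $d$. The enumeration of these functions goes back to Mitchell \cite{Mitchell}. Asymptotic formulas were obtained by Denisov \cite{Denisov} for fixed $d$ and by Canfield \textit{et al.} \cite{CGGMR} for $d$ up to order $n/\log n$. The method of Kuperberg, Lovett and Peled \cite{KLP} reaches a small constant multiple of $n$. In these ranges there are $2^{(1-o(1))N}$ such functions. At the other end, Siegenthaler's bound on the algebraic degree \cite{Sieg} shows that there are $2^{o(N)}$ once $d-n/2=\omega(\sqrt n)$; see \cite{CK} for refinements. To our knowledge, the order at which the count collapses has not been determined.

Our approach comes from polarization \cite{Arikan} over the reals. Haghighatshoar, Abbe and Telatar \cite{HAT12} discovered that the Hadamard transform of a discrete source exhibits \emph{absorption}: almost all conditional entropies tend to $0$. Yuan \textit{et al.} \cite{Yuan} made this quantitative and used it to attain the limit of lossless analog compression. In their argument the chain rule conserves entropy across each butterfly, while a discrete entropy power inequality (EPI) \cite{Tao,HAT14} forces a definite transfer from the difference to the sum. A second inequality shows that small entropies are almost additive. The rows that end up holding the entropy are selected by the process, however, and they are not the rows of low degree.

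Over $\F_2$, ordering the rows by degree leads to Reed--Muller codes and was studied by Abbe and Ye \cite{AY}. Abbe, Sandon, Shashkov and Viazovska \cite{ASSV} analyzed the entropies of whole levels by combining symmetry with the polynomial Freiman--Ruzsa (PFR) theorem of Gowers, Green, Manners and Tao \cite{GGMT}. Binary parities cannot identify a uniform $f$ unless all $N$ of them are given, so these results do not apply to our problem.

\subsection{Contributions}
We determine the transition in both problems. For large $n$, put
\begin{equation}\label{dpm}
d_-=\frac n2-\frac12\sqrt{n(\ln n+\ln\ln n)},\qquad d_+=\frac n2-\frac12\sqrt{n(\ln n-17\ln\ln n)}.
\end{equation}
We prove that a random Boolean function is determined by its coefficients of degree at most $d$ if $d\ge d_+$, and is far from determined if $d\le d_-$. The formal statement is Theorem \ref{main}. Both $d_-$ and $d_+$ equal $n/2-(\frac12+o(1))\sqrt{n\ln n}$, and their difference is $o(\sqrt n)$. Thus both of the earlier bounds are improved by an amount of order $\sqrt{n\log n}$.

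The constant $\frac12$ has a simple origin. A coefficient of degree $k$ has size about $2^{n/2}$, but the lower coefficients fix it modulo $2^k$. It therefore carries at most about $n/2-k$ new bits, and the threshold is where these bits add up to $N$. The difficulty is to show that the low levels really do collect the entropy of $f$.

To this end we run the absorption argument of \cite{HAT12,Yuan} on whole Fourier levels. This requires an EPI whose gain is proportional to the dimension of the level, and we prove one for integer vectors with an irreducible symmetry group. The use of levels, symmetry and PFR follows \cite{ASSV}. The passage from $\F_2^D$ to $\Z^D$ by repeatedly conditioning on residues modulo $2$ follows Green, Manners and Tao \cite{GMT}. Absorption leaves a small residual entropy. We remove it by an additivity estimate for sparse vectors, in the spirit of the second inequality of \cite{Yuan}.

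In summary:
\begin{itemize}
\item We locate the threshold for identifying a random Boolean function from its low-degree spectrum, up to $o(\sqrt n)$.
\item We show that the number of correlation-immune functions collapses at the same threshold.
\item We prove an EPI for isotropic integer vectors that gains nearly half a bit per dimension, unless the gain is already comparable, up to a small logarithmic factor, to the whole entropy.
\end{itemize}

\subsection{Notations and Paper Outline}
We write $[n]=\{1,\dots,n\}$, and $\binom md=0$ unless $0\le d\le m$. The symbol $\log$ has base $2$ and $\ln$ has base $\e$. Entropy $H$ and mutual information $I$ are in bits, and $h_2$ is the binary entropy function. All variables whose entropy is taken have finite support. A primed variable is an independent copy. For a subgroup or subspace $L$, the coset of $X$ is $X\bmod L$. A law on $\Z$ is symmetric if it is invariant under negation. The variable $\Bin(m)$ is binomial with parameters $m$ and $1/2$. Asymptotic notation refers to $n\to\infty$.

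Section \ref{prelim} collects the preliminaries. Section \ref{threshold} states the absorption theorem and derives the threshold. Section \ref{ci} treats correlation-immune functions. Section \ref{epi} proves the EPI, and Section \ref{absproof} applies it to absorption and to the counting of trades. Section \ref{conclusion} concludes. Several auxiliary lemmas are proved in the appendices.

\section{Preliminaries}\label{prelim}

\subsection{Low-Degree Spectrum}
For $g:\{0,1\}^m\to\R$ and $S\subset[m]$, let $\hat g(S)=\sum_x g(x)(-1)^{\sum_{i\in S}x_i}$. Write
\begin{equation}
U_d(g)=(\hat g(S))_{|S|=d},\qquad \Phi_d(g)=(\hat g(S))_{|S|\le d}
\end{equation}
for level $d$ and for the spectrum up to degree $d$. The vector $\Phi_d(g)$ is empty for $d<0$ and determines $g$ for $d\ge m$.

\begin{proposition}\label{basic}
The following hold for every integer $d\ge0$.
\begin{enumerate}
\item Let $g_0,g_1$ be the restrictions of $g:\{0,1\}^{m+1}\to\R$ to $x_{m+1}=0,1$. Then $\Phi_d(g)$ and
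$\big(\Phi_{d-1}(g_0),\Phi_{d-1}(g_1),U_d(g_0)+U_d(g_1)\big)$
are invertible linear functions of each other.
\item If $g$ is integer-valued, then $\Phi_{d-1}(g)$ determines $U_d(g)$ modulo $2^d$.
\item If $g\ne0$ and $\Phi_d(g)=0$, then $g$ has at least $2^{d+1}$ nonzero values.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{appA}.
\end{IEEEproof}

\begin{definition}[Trades]
A trade of strength $d$ is a function $g:\{0,1\}^n\to\{-1,0,1\}$ with $\Phi_d(g)=0$. Its weight is its number of nonzero values. We denote by $\mathcal T_{d,w}$ the set of trades of strength $d$ and weight $w$.
\end{definition}

Two Boolean functions have the same spectrum up to degree $d$ exactly when half their difference is a trade of strength $d$.

We will use the standard estimate
\begin{equation}\label{stirling}
2^{-m}\binom md=(1+o(1))\sqrt{\frac{2}{\pi m}}\exp\Big(-\frac{2(d-m/2)^2}{m}\Big),\qquad |d-m/2|\le m^{2/3},
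\end{equation}
which holds uniformly as $m\to\infty$.

\subsection{Entropy of Sums and Differences}
For independent $X,Y$ in an abelian group, define
\begin{equation}
J(X,Y)=H(X+Y)+H(X-Y)-H(X)-H(Y)\ge0.
\end{equation}
This quantity is unchanged when $X$ or $Y$ is translated. The next proposition is a form of the fibring inequality of \cite{GMT}.

\begin{proposition}\label{fibring}
Let $\pi$ be a homomorphism, and let $X_a,Y_b$ be independent with the laws of $X$ given $\pi X=a$ and of $Y$ given $\pi Y=b$. Then
\begin{equation}
J(X,Y)\ge J(\pi X,\pi Y)+\E_{a\sim\pi X,\,b\sim\pi Y}\,J(X_a,Y_b).
\end{equation}
\end{proposition}
\begin{IEEEproof}
For either sign, the chain rule and conditioning give $H(X\pm Y)\ge H(\pi X\pm\pi Y)+H(X\pm Y\mid\pi X,\pi Y)$. Add the two inequalities and subtract the chain rules for $H(X)$ and $H(Y)$.
\end{IEEEproof}

We rely on one deep result. For independent $X,Y$, let $\mathrm d[X;Y]=H(X-Y)-\frac12H(X)-\frac12H(Y)$.

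\begin{theorem}[Entropic PFR {\cite[Theorem 1.8]{GGMT}}]\label{pfr}
For independent $X,Y$ in $\F_2^r$, there is a subspace $K$ such that a uniform element $\xi_K$ of $K$ satisfies
$\mathrm d[X;\xi_K]+\mathrm d[Y;\xi_K]\le11\,\mathrm d[X;Y]$.
\end{theorem}

In $\F_2^r$ we have $J(X,Y)=2\,\mathrm d[X;Y]$ and $H(X+\xi_K)=H(X\bmod K)+\dim K$. The conclusion can therefore be written as
\begin{equation}\label{pfr2}
H(X\bmod K)+H(Y\bmod K)+\dim K\le\frac{H(X)+H(Y)}2+\frac{11}2J(X,Y).
\end{equation}

\section{The Threshold for the Low-Degree Spectrum}\label{threshold}
For a Boolean function $f$ of $n$ variables, let $\mathcal F_d(f)$ be the set of Boolean functions $\tilde f$ with $\Phi_d(\tilde f)=\Phi_d(f)$. Our main result is the following.

\begin{theorem}[Threshold for Identification]\label{main}
Fix $c>0$ and let $n$ be sufficiently large. Let $f$ be a uniformly random Boolean function of $n$ variables.
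\begin{enumerate}
\item If $d\ge d_+$, then $\P(|\mathcal F_d(f)|>1)\le2^{-2^d}$. Moreover, $|\mathcal F_d(f)|\le2^{N/n^c}$ for every Boolean $f$.
\item If $d\le d_-$, then $|\mathcal F_d(f)|\ge2^{(1-(\ln n)^{-1/4})N}$ with probability $1-O((\ln n)^{-1/4})$.
\end{enumerate}
\end{theorem}

\textbf{Remark: }For $d<n$, the failure probability in part 1) is at least $2^{-2^{d+1}}$. With this probability $f$ equals parity on a given subcube of dimension $d+1$, and negating $f$ there preserves $\Phi_d(f)$. The exponent in part 1) is thus optimal within a factor of $2$. By \eqref{stirling}, the number of coefficients of degree at most $\lceil d_+\rceil$ is $Nn^{-1/2+o(1)}$.

We first describe how the entropy of the spectrum evolves. We then state its absorption and an upper bound on it, and deduce Theorem \ref{main}.

\subsection{Evolution of the Level Entropies}
Let $Z$ be an integer-valued source with a symmetric law and entropy $h>0$. Let $Z_m:\{0,1\}^m\to\Z$ have \iid\ values with this law, and define
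\begin{equation}
H_m(d)=H(\Phi_d(Z_m)),\qquad r_m(d)=\frac{H(Z_m\mid\Phi_d(Z_m))}{2^mh}=1-\frac{H_m(d)}{2^mh}.
\end{equation}
Thus $r_m(d)$ is the fraction of the entropy that lies above degree $d$. It is nonincreasing in $d$, equals $1$ for $d<0$, and equals $0$ for $d\ge m$.

For $0\le d\le m$, put $U=U_d(Z_m)$ and $V=\Phi_{d-1}(Z_m)$. The gain of level $d$ under one butterfly is
\begin{equation}\label{gain}
\Delta_m(d)=H(U+U'\mid V,V')-H(U\mid V)\ge0.
\end{equation}
Set $\Delta_m(d)=0$ for other $d$. Proposition \ref{basic} gives $H_{m+1}(d)=2H_m(d-1)+H(U+U'\mid V,V')$, and $H(U\mid V)=H_m(d)-H_m(d-1)$. Hence, for all integers $d$,
\begin{equation}\label{rec}
r_{m+1}(d)=\frac{r_m(d-1)+r_m(d)}2-\frac{\Delta_m(d)}{2^{m+1}h}.
\end{equation}
Dropping the last term and inducting on $m$ yields
\begin{equation}\label{bintail}
r_m(d)\le\P(\Bin(m)>d).
\end{equation}
Without gains, the entropy would be spread binomially around degree $m/2$. Each gain moves some of it to a lower degree.

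\subsection{Absorption into the Low Levels}
The accumulated gains move almost all of the entropy below degree $d_+$.

\begin{theorem}[Absorption]\label{absorption}
There is an absolute constant $n_0$ with the following property. If $n\ge n_0$ and $Z$ is a symmetric integer source with $|Z|\le N^2$ and $0<h\le\ln^2n$, then
\begin{equation}
r_n(d)\le\exp(-\ln^{3/2}n)\qquad\text{for all }d\ge d_+.
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Section \ref{absproofA}.
\end{IEEEproof}

For a Boolean source, the remaining entropy $Nr_n(d)$ may still be large. However, Theorem \ref{absorption} applies to many sources, and it gives a bound on the number of trades of every weight.

\begin{theorem}[Scarcity of Trades]\label{trades}
Fix $c>0$. For sufficiently large $n$, all $d\ge d_+$ and all $w\ge1$, we have $|\mathcal T_{d,w}|\le2^{w/n^c}$.
\end{theorem}
\begin{IEEEproof}
See Section \ref{absproofB}.
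\end{IEEEproof}

\subsection{Entropy Budget of the Low Levels}
The next lemma bounds the entropy that one level can hold. It allows conditioning on an event, which will be needed in Section \ref{ci}.

\begin{lemma}\label{budget}
Let $n\ge2$ and $0\le d\le m/2$. Let $f$ be a uniformly random Boolean function of $m$ variables, and let $\mathcal A$ be an event of positive probability. Under the law of $f$ given $\mathcal A$,
\begin{equation}
H(U_d(f)\mid\Phi_{d-1}(f))\le\binom md\Big(\frac m2-d+\log(6n)\Big)+\frac1{n^2}\log\frac1{\P(\mathcal A)}.
\end{equation}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{appB}.
\end{IEEEproof}

Define the total budget
\begin{equation}
Q(m,d)=\sum_{k=0}^d\binom mk\Big(\frac m2-k+\log(6n)\Big).
\end{equation}

\begin{corollary}\label{budgetcor}
If $0\le d\le d_-$, then a uniformly random Boolean function of $n$ variables satisfies
\begin{equation}
H(\Phi_d(f))\le Q(n,d)=O\big(N/\sqrt{\ln n}\big).
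\end{equation}
\end{corollary}
\begin{IEEEproof}
The inequality follows by summing Lemma \ref{budget} over the levels, with no conditioning. For the estimate it suffices to take $d=\lfloor d_-\rfloor$. Then $\log(6n)\le n/2-k$ for all $k\le d$ and large $n$. Since $(n/2-k)\binom nk=\frac n2\big[\binom{n-1}k-\binom{n-1}{k-1}\big]$, the sum telescopes, and
\begin{equation}
Q(n,d)\le n\binom{n-1}d\le n\binom nd.
\end{equation}
By \eqref{stirling} and \eqref{dpm}, the right side is $O\big(\sqrt n\,N\,(n\ln n)^{-1/2}\big)$.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{main}}
Let $d\ge d_+$. If $\tilde f\in\mathcal F_d(f)$ differs from $f$, then $g=(f-\tilde f)/2$ is a nonzero trade, and $f=g$ on the support of $g$. For a given trade of weight $w$, this agreement has probability $2^{-w}$. Proposition \ref{basic} and Theorem \ref{trades} give
\begin{equation}
\P(|\mathcal F_d(f)|>1)\le\sum_{w\ge2^{d+1}}2^{-w}|\mathcal T_{d,w}|\le\sum_{w\ge2^{d+1}}2^{-3w/4}\le2^{-2^d}.
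\end{equation}
For a fixed $f$, the map $\tilde f\mapsto g$ is injective. Applying Theorem \ref{trades} with $c+1$ in place of $c$, we get
\begin{equation}
|\mathcal F_d(f)|\le1+N2^{N/n^{c+1}}\le2^{N/n^c}.
\end{equation}

Now let $d\le d_-$. The random variable $N-\log|\mathcal F_d(f)|$ is nonnegative and has mean $H(\Phi_d(f))$. Part 2) follows from Corollary \ref{budgetcor} and Markov's inequality. \hfill$\blacksquare$

\section{The Number of Correlation-Immune Functions}\label{ci}
Let $\mathrm{CI}(n,d)$ be the number of Boolean functions of $n$ variables with $\hat f(S)=0$ for $1\le|S|\le d$. Let $\mathrm{Res}(n,d)$ count those that are also balanced. These are the $d$-resilient functions, and they are characterized by $\Phi_d(f)=0$.

\begin{theorem}\label{citheorem}
Fix $c>0$ and let $n$ be sufficiently large.
\begin{enumerate}
\item If $d\ge d_+$, then $\mathrm{Res}(n,d)\le\mathrm{CI}(n,d)\le2^{N/n^c}$.
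\item If $0\le d\le d_-$, then $\mathrm{CI}(n,d)\ge\mathrm{Res}(n,d)\ge2^{N-O(N/\sqrt{\ln n})}$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
The coefficient $\hat f(\emptyset)$ takes at most $N+1$ values. The correlation-immune functions therefore form at most $N+1$ classes $\mathcal F_d(f)$, and part 1) follows from Theorem \ref{main} with $c+1$ in place of $c$.

Part 2) concerns one particular spectrum, so it does not follow from Theorem \ref{main}. Let $\ell(m,d)=-\log\P(\Phi_d(f)=0)$ for a uniformly random function of $m$ variables, and let $\eta=n^{-2}$. We show by induction on $m$ that
\begin{equation}\label{ellbound}
\ell(m,d)\le(1+\eta)^mQ(m,d),\qquad -1\le d\le(m-1)/2.
\end{equation}
Both sides vanish for $d=-1$, which covers $m=0$.

Let $0\le d\le m/2$. The event $\mathcal A=\{\Phi_{d-1}(f)=0\}$ has positive probability by the inductive hypothesis. Let $U$ have the law of $U_d(f)$ given $\mathcal A$. This law is invariant under negation, so Jensen's inequality gives
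\begin{equation}
\P(U+U'=0)=\sum_u\P(U=u)^2\ge2^{-H(U)}.
\end{equation}
By Proposition \ref{basic} and Lemma \ref{budget},
\begin{equation}
\ell(m+1,d)\le2\ell(m,d-1)+H(U)\le(2+\eta)\ell(m,d-1)+\binom md\Big(\frac m2-d+\log(6n)\Big).
\end{equation}
Pascal's rule gives
\begin{equation}
Q(m+1,d)=2Q(m,d-1)+\binom md\Big(\frac m2-d+\log(6n)+\frac12\Big).
\end{equation}
This proves \eqref{ellbound} for $m+1$. Since $(1+\eta)^n\le2$ for $n\ge2$, we have $\log\mathrm{Res}(n,d)\ge N-2Q(n,d)$. Corollary \ref{budgetcor} completes the proof.
\end{IEEEproof}

\section{Basic Hadamard Transform of Isotropic Vectors}\label{epi}
In this section we bound the gain \eqref{gain} from below. A scalar EPI applied one coordinate at a time is not enough, because a few coordinates might determine all the others. We use the symmetry of a Fourier level to exclude this.

\begin{definition}[Isotropic Pair]
Let $U$ take values in $\Z^D$. The pair $(U,V)$ is isotropic if there is a group $\Gamma$ of signed permutation matrices such that:
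\begin{enumerate}
\item $-\mathsf I\in\Gamma$, and only scalar matrices commute with all of $\Gamma$;
\item for each $\gamma\in\Gamma$ there is a bijection $t_\gamma$ such that $(\gamma U,t_\gamma(V))$ has the law of $(U,V)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{iso}
For a symmetric source and $0\le d\le m$, the pair $(U_d(Z_m),\Phi_{d-1}(Z_m))$ is isotropic.
\end{proposition}
\begin{IEEEproof}
The law of $Z_m$ is invariant under negation, translations of the cube and permutations of the variables. Each of these acts on every level by a signed permutation. Translation by $a$ multiplies coordinate $S$ by $(-1)^{\sum_{i\in S}a_i}$. These characters are distinct, so a matrix commuting with all translations is diagonal. Permutations act transitively on the level, so its diagonal entries must be equal.
\end{IEEEproof}

\begin{theorem}[EPI for Isotropic Vectors]\label{epitheorem}
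Let $(U,V)$ be isotropic with $U\in\Z^D\cap[-A,A]^D$, where $A\ge1$. Put $b=\log(2A+1)$. For every $\epsilon\in(0,1/2)$,
\begin{equation}
\Delta:=H(U+U'\mid V,V')-H(U\mid V)\ge\min\Big\{\Big(\frac12-\epsilon\Big)D,\ \frac{\epsilon^2H(U\mid V)}{24(1+\ln b)}\Big\}.
\end{equation}
\end{theorem}

\textbf{Remark: }The constant $\frac12$ is optimal, as shown by independent centered binomial coordinates of large variance.

The proof rests on the following lemma, which needs no symmetry. It says that after revealing $O(J/\epsilon)$ bits, an integer vector is confined to a subspace of dimension about $J$.

\begin{lemma}\label{decomp}
Let $X,Y$ be independent in $\Z^D$, and let $\epsilon\in(0,1/2)$. There is a random pair $(\mu,L)$, taking finitely many values, with the following properties. The law $\mu$ is supported on a translate of the linear subspace $L\subset\R^D$, the mixture $\E\mu$ is the law of $X$, and
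\begin{equation}\label{decompeq}
(1-\epsilon)\,\E\dim L+\frac\epsilon{11}\big(H(X)-\E H(\mu)\big)\le J(X,Y).
\end{equation}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{appC}.
\end{IEEEproof}

Both terms on the left of \eqref{decompeq} are nonnegative, the second by concavity of entropy.

\begin{IEEEproof}[Proof of Theorem \ref{epitheorem}]
Assume $\Delta<(\frac12-\epsilon)D$. For a fixed subspace $L$, define $\varrho(L)=H(U\bmod L\mid V)$. Isotropy gives $\varrho(\gamma L)=\varrho(L)$ for all $\gamma\in\Gamma$.

\textbf{Part 1: A subspace that captures most of the entropy.} Draw $v,v'$ independently from the law of $V$. Let $X$ and $Y$ be independent with the laws of $U$ given $V=v$ and given $V=v'$. Since $-\mathsf I\in\Gamma$, we have $H(U-U'\mid V,V')=H(U+U'\mid V,V')$. Hence $\E_{v,v'}J(X,Y)=2\Delta$. Applying Lemma \ref{decomp} for each $(v,v')$ produces a random pair $(\mu,L)$ with
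\begin{equation}\label{twobounds}
\E\dim L\le\frac{2\Delta}{1-\epsilon},\qquad \E H(\mu)\ge H(U\mid V)-\frac{22\Delta}\epsilon.
\end{equation}

Fix a value of $(\mu,L)$. Let $X_\mu\sim\mu$, and let $W$ be independent of $X_\mu$. The cosets $(W+X_\mu)\bmod L$ and $W\bmod L$ determine each other. Therefore
\begin{equation}
H(W+X_\mu)=H(W\bmod L)+H(W+X_\mu\mid W\bmod L)\ge H(W\bmod L)+H(\mu).
\end{equation}
Give $W$ the law of $U$ given $V=v''$, where $v''$ is a third independent sample. By concavity, the average of the left side over $\mu$ is at most $H(W+X)$. Averaging also over $v,v',v''$ yields
\begin{equation}
H(U\mid V)+\Delta\ge\E\varrho(L)+\E H(\mu).
\end{equation}
With \eqref{twobounds}, this gives
\begin{equation}\label{varrho}
\E\varrho(L)\le23\Delta/\epsilon.
\end{equation}

\textbf{Part 2: Intersecting its images.} Put $\delta=\E\dim L/D$. Our assumption and \eqref{twobounds} imply
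\begin{equation}
\delta\le\frac{1-2\epsilon}{1-\epsilon}\le1-\epsilon,\qquad \delta D\le4\Delta.
\end{equation}
Let $L_1,\dots,L_k$ be independent copies of $\gamma L$, where $\gamma$ is uniform on $\Gamma$ and independent of $L$. Write $P_L$ for the orthogonal projection onto $L$. The matrix $\E P_{L_i}$ commutes with $\Gamma$ and has trace $\delta D$, so it equals $\delta\mathsf I$. For any fixed subspace $M$, it follows that
\begin{equation}
\E\dim(M\cap L_i)\le\E\operatorname{tr}(P_MP_{L_i})=\delta\dim M.
\end{equation}
Thus $L_*=L_1\cap\dots\cap L_k$ satisfies $\E\dim L_*\le\delta^kD$.

The cosets $U\bmod L_i$ together determine $U\bmod L_*$. A translate of $L_*$ contains at most $(2A+1)^{\dim L_*}$ possible values of $U$, because some $\dim L_*$ coordinates determine a point of it. So for every realization of the subspaces,
\begin{equation}
H(U\mid V)\le\sum_{i=1}^k\varrho(L_i)+b\dim L_*.
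\end{equation}
Choose $k=1+\lceil\epsilon^{-1}\ln b\rceil$. Then $b\delta^{k-1}\le1$ and $k\le(1+\ln b)/\epsilon$. Taking expectations and using \eqref{varrho}, we obtain
\begin{equation}
H(U\mid V)\le\frac{23k\Delta}\epsilon+4\Delta\le\frac{24(1+\ln b)}{\epsilon^2}\Delta,
\end{equation}
which proves the theorem.
\end{IEEEproof}

\section{Proofs of the Absorption and of the Scarcity of Trades}\label{absproof}

\subsection{Proof of Theorem \ref{absorption}}\label{absproofA}
We divide the transform into two stages. For the first $m_0$ butterflies we use only \eqref{bintail}. For the remaining ones we use the EPI. Throughout, $n$ is larger than an absolute constant, and
\begin{equation}
m_0=\Big\lceil n-\frac n{\ln n}\Big\rceil,\quad
\tau=\frac12\sqrt{n(\ln n-16\ln\ln n)},\quad
\beta=\frac1{500\ln n},\quad
\rho=\frac{\ln^5n}n,\quad
\lambda=\frac{\ln^2n}{\sqrt n}.
\end{equation}

\textbf{Part 1: One step.} For $m\le n$, every Fourier coefficient of $Z_m$ is at most $N^3$ in absolute value. Apply Theorem \ref{epitheorem} with $A=N^3$ and $\epsilon=1/4$, using Proposition \ref{iso}. Since $384(1+\ln(3n+2))\le500\ln n$, we get
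\begin{equation}
\Delta_m(d)\ge\min\Big\{\frac14\binom md,\ \beta\big(H_m(d)-H_m(d-1)\big)\Big\}.
\end{equation}
Write $\bar r=(r_m(d-1)+r_m(d))/2$. Then \eqref{rec} becomes
\begin{equation}\label{step1}
r_{m+1}(d)\le\max\Big\{\bar r-\frac{\binom md}{2^{m+3}h},\ \frac{(1-\beta)r_m(d-1)+(1+\beta)r_m(d)}2\Big\}.
\end{equation}

We claim that for $m_0\le m<n$ and $d\ge m/2-\tau$,
\begin{equation}\label{reward}
\frac{\binom md}{2^{m+3}h}\ge\rho\bar r.
\end{equation}
Suppose first that $d\le m/2$. Since $n/m\le1+2/\ln n$, we have $2\tau^2/m\le\frac12\ln n-8\ln\ln n+1$. By \eqref{stirling}, $2^{-m}\binom md$ is at least a positive constant times $n^{-1}\ln^8n$. As $h\le\ln^2n$ and $\bar r\le1$, this proves \eqref{reward}.

Suppose next that $m/2<d\le m$. Log-concavity of the binomial coefficients gives
\begin{equation}
\sum_{j\ge0}\frac{\binom m{d+j}}{\binom md}\le\sum_{j\ge0}\frac{\binom m{\lceil m/2\rceil+j}}{\binom m{\lceil m/2\rceil}}\le2\sqrt m.
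\end{equation}
Hence \eqref{bintail} implies $\bar r\le\P(\Bin(m)\ge d)\le2\sqrt n\,2^{-m}\binom md$. This proves \eqref{reward}, because $16\rho h\sqrt n\le1$. Finally, $\bar r=0$ if $d>m$.

\textbf{Part 2: Iteration.} We prove that for $m_0\le m\le n$ and all integers $d$,
\begin{equation}\label{super}
r_m(d)\le a_m\e^{-\lambda(d-m/2)},\qquad a_m=\max\big\{\e^{\lambda^2n/8-\rho(m-m_0)/2},\ \e^{-\lambda\tau}\big\}.
\end{equation}
For $m=m_0$ this follows from \eqref{bintail} and the bound $\E\,\e^{\lambda(\Bin(m)-m/2)}\le\e^{\lambda^2m/8}$.

Assume \eqref{super} for some $m<n$, and put $s=d-(m+1)/2$. If $s\le-\tau$, then $a_{m+1}\e^{-\lambda s}\ge1$ and there is nothing to prove. Otherwise \eqref{reward} applies, so the first entry of the maximum in \eqref{step1} is at most $(1-\rho)\bar r$. Substituting the inductive hypothesis in both entries gives
\begin{equation}
r_{m+1}(d)\le a_m\e^{-\lambda s}\cosh(\lambda/2)\max\{1-\rho,\ 1-\beta\tanh(\lambda/2)\}.
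\end{equation}
Our parameters satisfy $\beta\tanh(\lambda/2)\ge\rho$ and $\cosh(\lambda/2)\le\e^{\lambda^2/8}\le\e^{\rho/2}$. The right side is therefore at most $a_m\e^{-\rho/2}\e^{-\lambda s}\le a_{m+1}\e^{-\lambda s}$, which proves \eqref{super}.

\textbf{Part 3: Conclusion.} We have $\rho(n-m_0)/2=(\frac12-o(1))\ln^4n$, while $\lambda^2n/8=\frac18\ln^4n$ and $\lambda\tau\le\ln^{5/2}n$. Hence $a_n=\e^{-\lambda\tau}$. For $d\ge d_+$,
\begin{equation}
d-\frac n2+\tau\ge\frac{\sqrt n\,\ln\ln n}{4\sqrt{\ln n}}\ge\sqrt{\frac n{\ln n}}.
\end{equation}
Thus \eqref{super} gives $r_n(d)\le\exp(-\lambda\sqrt{n/\ln n})=\exp(-\ln^{3/2}n)$. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{trades}}\label{absproofB}
We add up independent random trades until their sum is dense. Absorption shows that this sum has little entropy. The following lemma then transfers the bound back to a single trade.

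\begin{lemma}\label{additive}
Let $G_1,\dots,G_k$ be \iid\ copies of a random vector $G\in\{-1,0,1\}^N$, and suppose that each coordinate of $G$ is nonzero with probability at most $1/k$. Let
\begin{equation}
q=\frac1N\sum_{j=1}^N\E\Big[1-\max_a\P\big(G(j)=a\mid G(1),\dots,G(j-1)\big)\Big]
\end{equation}
be the average error probability of sequential maximum a posteriori (MAP) prediction of $G$. Then
\begin{equation}
H(G_1+\dots+G_k)\ge\frac{kNq}3,\qquad H(G)\le N(h_2(q)+q).
\end{equation}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{appD}.
\end{IEEEproof}

Suppose $\mathcal T_{d,w}$ is nonempty, and let $G$ be uniform on it. Put $p=w/N$. The set $\mathcal T_{d,w}$ is invariant under translations of the cube and under negation. Each value $G(x)$ therefore equals $1$ and $-1$ with probability $p/2$ each. Let
\begin{equation}
k=\lfloor1/p\rfloor\ge\frac1{2p},\qquad W=G_1+\dots+G_k.
\end{equation}
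Then $\Phi_d(W)=0$. All values $W(x)$ have one and the same symmetric, nonconstant law $\nu$, with variance $kp\le1$ and support in $[-N,N]$.

\textbf{Part 1: The sum has small entropy.} Let $l=\lceil n^{c+3}\rceil$, and let $\xi_0,\dots,\xi_l$ be \iid\ with law $\nu$. Take the source $Z=\xi_1+\dots+\xi_l$, with $Z_n$ independent of $W$. An integer variable of variance $v$ has entropy at most $\frac12\log(2\pi\e(v+\frac1{12}))$ \cite[Chapter 8]{CT}. For large $n$, both $H(Z)$ and $H(\xi_0+Z)$ are thus at most $\ln^2n$. Also $|Z|\le lN\le N^2$, so Theorem \ref{absorption} applies to $Z$.

The $\xi_i$ are independent and play symmetric roles in $\xi_0+Z$. Hence
\begin{equation}
(l+1)\,I(\xi_0;\xi_0+Z)\le I(\xi_0,\dots,\xi_l;\xi_0+Z)\le\ln^2n.
\end{equation}
By subadditivity of entropy,
\begin{equation}\label{Iterm}
I(W;W+Z_n)=H(W+Z_n)-NH(Z)\le N\,I(\xi_0;\xi_0+Z)\le\frac{N\ln^2n}{l+1}.
\end{equation}
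Since $\Phi_d(W+Z_n)=\Phi_d(Z_n)$, Theorem \ref{absorption} gives
\begin{equation}\label{Hterm}
H(W\mid W+Z_n)=H(Z_n\mid W+Z_n)\le H(Z_n\mid\Phi_d(Z_n))\le N\ln^2n\cdot\exp(-\ln^{3/2}n).
\end{equation}
Adding \eqref{Iterm} and \eqref{Hterm}, we obtain $H(W)\le\epsilon N$ with $\epsilon=n^{-c-2}$, provided that $n$ is large in terms of $c$.

\textbf{Part 2: So does each summand.} Lemma \ref{additive} gives $q\le3\epsilon/k\le6\epsilon p$. On $[0,1/2]$, the function $h_2(t)+t$ is increasing and is at most $t(\log(1/t)+3)$. Since $p\ge1/N$,
\begin{equation}
\log|\mathcal T_{d,w}|=H(G)\le6\epsilon w\big(n+\log(1/\epsilon)+3\big)\le w/n^c
\end{equation}
for large $n$, uniformly in $d$ and $w$. \hfill$\blacksquare$

\section{Conclusion and Future Works}\label{conclusion}
We have shown that a random Boolean function is determined by its Fourier coefficients up to degree $n/2-(\frac12+o(1))\sqrt{n\ln n}$, and that no substantially smaller degree suffices. The number of correlation-immune functions collapses at the same point. Both results come from entropy absorption under the real Hadamard transform, applied to whole levels through an EPI for isotropic integer vectors.

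Two questions remain. First, our bounds leave a window of width $O(\sqrt{n/\log n}\,\log\log n)$. We expect the exact threshold to be where the budget $Q(n,d)$ reaches $N$, but our lower bound on the entropy falls short of this budget by a power of $\log n$. Second, the result is information-theoretic. We do not know how to recover $f$ from $\Phi_d(f)$ in time polynomial in $N$ when $d$ is near $d_+$.

\appendices
\section{Proof of Proposition \ref{basic}}\label{appA}
For $S\subset[m]$ we have
\begin{equation}
\hat g(S)=\hat g_0(S)+\hat g_1(S),\qquad \hat g(S\cup\{m+1\})=\hat g_0(S)-\hat g_1(S).
\end{equation}
So $\Phi_d(g)$ consists of the sums for $|S|\le d$ and the differences for $|S|\le d-1$. This proves 1).

For 2), let $|S|=d$. Then
\begin{equation}
\sum_{T\subset S}(-1)^{|T|}\hat g(T)=\sum_xg(x)\prod_{i\in S}\big(1-(-1)^{x_i}\big)\in2^d\Z,
\end{equation}
and every term on the left other than $T=S$ is part of $\Phi_{d-1}(g)$.

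We prove 3) by induction on the number of variables. The statement is trivial for $d=-1$, and it is vacuous for $d\ge0$ when there are no variables. If $g_0$ and $g_1$ are both nonzero, then by 1) each has $\Phi_{d-1}=0$ and hence at least $2^d$ nonzero values. If one of them is zero, the other has $\Phi_d=0$ and hence at least $2^{d+1}$ nonzero values. \hfill$\blacksquare$

\section{Proof of Lemma \ref{budget}}\label{appB}
Put $D=\binom md$ and $U=U_d(f)$. Then $\|U\|^2=2^m\|Pf\|^2$, where $P$ is the orthogonal projection onto the span of the characters of degree $d$. Let $\xi$ be a standard Gaussian vector in this span. Under the unconditioned law of $f$, the inequality $\cosh t\le\e^{t^2/2}$ gives
\begin{equation}
\E\,\e^{\|Pf\|^2/4}=\E\,\e^{\langle\xi,f\rangle/\sqrt2}\le\E\,\e^{\|\xi\|^2/4}=2^{D/2}.
\end{equation}
Let $F(u)=\|u\|^2/(4n^22^m)$. By Jensen's inequality,
\begin{equation}\label{energy}
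(\log\e)\,\E[F(U)\mid\mathcal A]\le\frac1{n^2}\Big(\frac D2+\log\frac1{\P(\mathcal A)}\Big).
\end{equation}

Given $\Phi_{d-1}(f)$, Proposition \ref{basic} confines $U$ to a coset $C$ of $2^d\Z^D$. Comparing each one-dimensional sum with an integral, we have
\begin{equation}\label{partition}
\sum_{u\in C}\e^{-F(u)}\le\big(1+2\sqrt\pi\,n2^{m/2-d}\big)^D\le\big(5n2^{m/2-d}\big)^D.
\end{equation}
By Gibbs' inequality, any law on $C$ has entropy at most $(\log\e)\,\E F+\log\sum_{u\in C}\e^{-F(u)}$. Average this over $\Phi_{d-1}(f)$ given $\mathcal A$, and insert \eqref{energy} and \eqref{partition}. The lemma follows because $1/(2n^2)\le\log(6/5)$. \hfill$\blacksquare$

\section{Proof of Lemma \ref{decomp}}\label{appC}
We first derive a consequence of Theorem \ref{pfr}.

\begin{lemma}\label{quotient}
Let $X,Y$ be independent in $\F_2^r$, and let $\epsilon\in(0,1/2)$. There is a subspace $K$, with quotient map $\pi$, such that
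\begin{equation}
(1-\epsilon)\dim K\le\frac{H(X)+H(Y)}2,\qquad \frac\epsilon{11}\big(H(\pi X)+H(\pi Y)\big)\le J(\pi X,\pi Y).
\end{equation}
\end{lemma}
\begin{IEEEproof}
Write $\sigma(K)=H(X\bmod K)+H(Y\bmod K)$. Choose $K$ to minimize $\sigma(K)/2+(1-\epsilon)\dim K$. Comparison with the zero subspace gives the first inequality.

Apply \eqref{pfr2} to $\pi X$ and $\pi Y$. We obtain a subspace $K_1\supset K$ such that, with $j=\dim K_1-\dim K$,
\begin{equation}
\sigma(K_1)+j\le\frac{\sigma(K)}2+\frac{11}2J(\pi X,\pi Y).
\end{equation}
By the minimality of $K$ and since $\epsilon<1/2$,
\begin{equation}
\frac{\sigma(K)}2\le\frac{\sigma(K_1)}2+(1-\epsilon)j\le(1-\epsilon)\big(\sigma(K_1)+j\big)\le(1-\epsilon)\frac{\sigma(K)}2+\frac{11}2J(\pi X,\pi Y).
\end{equation}
Rearranging gives the second inequality.
\end{IEEEproof}

We now prove Lemma \ref{decomp} by induction on the sum of the sizes of the two supports. After translating $X$ and $Y$, we may assume that both supports contain $0$. Let $\Lambda\cong\Z^r$ be the group they generate, and let $\varphi:\Lambda\to\Lambda/2\Lambda\cong\F_2^r$ be the reduction map. Apply Lemma \ref{quotient} to $\varphi X$ and $\varphi Y$ to obtain a subspace $K$.

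\textbf{Case 1: $K=\Lambda/2\Lambda$.} This includes the base case $r=0$. The pair $(X+Y,X-Y)$ determines $(X,Y)$, so $J(X,Y)=I(X+Y;X-Y)$. The two variables $X+Y$ and $X-Y$ have the same image under $\varphi$. Therefore
\begin{equation}
J(X,Y)\ge H(\varphi X+\varphi Y)\ge\frac{H(\varphi X)+H(\varphi Y)}2\ge(1-\epsilon)r.
\end{equation}
Take $\mu$ to be the law of $X$ and $L$ to be the real span of $\Lambda$.

\textbf{Case 2: $K$ is a proper subspace.} Let $\pi$ be the quotient map from $\Lambda$ onto the nonzero group $(\Lambda/2\Lambda)/K$. The supports generate $\Lambda$ and both contain $0$, so $\pi$ is nonconstant on at least one of them. Each pair $(X_a,Y_b)$ in Proposition \ref{fibring} thus has a smaller total support.

Draw $a\sim\pi X$ and $b\sim\pi Y$ independently. Then draw $(\mu,L)$ as given by the inductive hypothesis for $(X_a,Y_b)$. The mixture $\E\mu$ is the law of $X$. Proposition \ref{fibring} and Lemma \ref{quotient} give
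\begin{equation}
J(X,Y)\ge\frac\epsilon{11}H(\pi X)+(1-\epsilon)\,\E\dim L+\frac\epsilon{11}\big(H(X\mid\pi X)-\E H(\mu)\big).
\end{equation}
Since $H(\pi X)+H(X\mid\pi X)=H(X)$, this is \eqref{decompeq}. \hfill$\blacksquare$

\section{Proof of Lemma \ref{additive}}\label{appD}
Let $q_j$ be the $j$-th expectation in the definition of $q$. Always predicting $0$ shows that $q_j\le1/k$. By Fano's inequality, the conditional entropy of $G(j)$ given the earlier coordinates is at most $h_2(q_j)+q_j$. The chain rule and concavity give the upper bound on $H(G)$.

For the lower bound, let $\omega=\e^{2\pi\mathrm i/3}$. Every integer variable $\xi$ satisfies
\begin{equation}\label{mod3}
|\E\,\omega^\xi|^2=1-\frac32\P(\xi\not\equiv\xi'\bmod3).
\end{equation}
Let $\xi_1,\dots,\xi_k\in\{-1,0,1\}$ be independent, and put $\theta_i=1-\max_a\P(\xi_i=a)$. The three values are distinct modulo $3$, and $\P(\xi_i\ne\xi_i')\ge\theta_i$. Hence $|\E\,\omega^{\xi_i}|^2\le1-\theta_i$. Applying \eqref{mod3} to $\zeta=\xi_1+\dots+\xi_k$, we obtain
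\begin{equation}\label{sumlower}
H(\zeta)\ge-\log\P(\zeta=\zeta')\ge\P(\zeta\not\equiv\zeta'\bmod3)\ge\frac23\Big(1-\prod_{i=1}^k(1-\theta_i)\Big).
\end{equation}

Now condition on the first $j-1$ coordinates of each of $G_1,\dots,G_k$. The variables $G_i(j)$ remain independent. As functions of the conditioning, the corresponding $\theta_i$ are \iid\ with mean $q_j$. By \eqref{sumlower}, the conditional entropy of $\sum_iG_i(j)$ is at least
\begin{equation}
\frac23\big(1-(1-q_j)^k\big)\ge\frac{kq_j}3,
\end{equation}
where we used $kq_j\le1$. The conditioning determines the first $j-1$ coordinates of $G_1+\dots+G_k$. Summing over $j$ by the chain rule completes the proof. \hfill$\blacksquare$

\end{document}
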